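\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\QCA}{\mathrm{QCA}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Ad}{Ad}
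\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\title{Quantum cellular automata, invertible phases and the chiral central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum cellular automata (QCA) and invertible phases of lattice systems with infinite-dimensional local Hilbert spaces. We show that the two classifications coincide over every uniformly locally finite metric space, which was known for spaces of the form $X\times\ZZ$. We then use modular theory to define a chiral central charge for every bosonic invertible quasi-local algebra over $\ZZ$. It is an additive invariant of the Brauer class, it equals the Virasoro central charge for holomorphic conformal nets, and it is always a multiple of $8$. Hence the $E_8$ phase generates a direct summand $\ZZ$ of the groups of two-dimensional bosonic invertible phases and QCA. Whether the complementary summand vanishes remains open.
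\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A state of a quantum lattice system is \emph{invertible} if it can be disentangled after stacking it with a second state. The phases of such states form an abelian group. For bosonic systems in two dimensions this group is expected to be $\ZZ$, generated by the $E_8$ state and detected by the chiral central charge $c_-\in 8\ZZ$ of the edge modes \cite{Kit06,Kit13}. The first obstacle to a proof is to define $c_-$, since a general state comes with no conformal field theory on its edge.

Jones, Sopenko and Thorngren \cite{JST} placed this problem in a setting with infinite-dimensional local Hilbert spaces. Building on work of Haah \cite{Haah}, they proved that for every uniformly locally finite metric space $X$,
\begin{equation}\label{eq:JST}
\QCA(X\times\ZZ)\cong\Br(X)\cong\IP(X\times\ZZ),
\end{equation}
and likewise for fermions. The three groups classify QCA, invertible quasi-local algebras and invertible states. They also proved that the discretization of a holomorphic conformal net is invertible \cite[Theorem E]{JST}, and that its Brauer class is non-zero if the central charge is not divisible by $3$. They announced that every non-zero central charge gives a non-zero class, and conjectured that $\Br(\ZZ)\cong\ZZ$ with the $(E_8)_1$ net as generator.

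We strengthen these results in two ways. First, the comparison of QCA with invertible phases needs no factor of $\ZZ$.

\begin{theoremA}
Let $X$ be any uniformly locally finite metric space. Applying a QCA to an unentangled state induces an isomorphism $\QCA(X)\cong\IP(X)$. The same holds for fermions.
\end{theoremA}

Our main result constructs the chiral central charge and proves its quantization.

\begin{theoremB}
There is a homomorphism $c_-:\Br(\ZZ)\to\RR$ with the following properties.
\begin{enumerate}
\item If $\CA$ is a holomorphic conformal net with Virasoro central charge $c$, then its discretization satisfies $c_-(\CA^{\mathrm{dis.}})=c$.
\item The image of $c_-$ is exactly $8\ZZ$.
\end{enumerate}
\end{theoremB}

Part (1) is Theorem \ref{thm:cft}, and the inclusion of the image in $8\ZZ$ is Theorem \ref{thm:quant}. The $(E_8)_1$ net is holomorphic with $c=8$ \cite{DX}, so the image is all of $8\ZZ$. Combining this with \eqref{eq:JST} gives the following.

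\begin{corollaryC}
We have $\QCA(\ZZ^2)\cong\IP(\ZZ^2)\cong\Br(\ZZ)\cong\ZZ\oplus\ker c_-$, where the summand $\ZZ$ is generated by the $E_8$ class. In particular, this class has infinite order and is not a proper multiple of any class. Holomorphic conformal nets with different central charges are never Brauer equivalent, and the central charge of every holomorphic conformal net lies in $8\ZZ$.
\end{corollaryC}

The invariant is defined as follows. Let $M$ be the von Neumann algebra of the whole line in a state with finite correlation length. We show that, after adding ancillas, $M$ carries a weight $\varphi$ whose modular flow is the product of a flow $\alpha^-$ acting on the far left and a flow $\alpha^+$ acting on the far right. The product preserves $\varphi$, but the two factors may rescale it:
\[
\varphi\circ\alpha^\pm_s=e^{\pm\kappa s}\varphi .
\]
We put $c_-=12\kappa/\pi$. To prove quantization we continue $\alpha^-$ to imaginary time. The KMS condition then shows that a certain reordering of local operators, which can be pictured as a Dehn twist along the thermal circle, multiplies $\varphi$ by $e^{i\kappa}$. For two copies of the system glued along an interval, two such twists are the same as one twist of the double cover. This gives $e^{4i\kappa}=e^{i\kappa}$.

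\begin{remark}
Corollary C falls short of the conjecture of \cite{JST}, which is now equivalent to $\ker c_-=0$. We do not prove this, even for the difference of two holomorphic nets with equal central charge. We also do not treat the fermionic analogue of Theorem B, or states whose disentangling automorphisms have tails.
\end{remark}

\begin{remark}
The closest earlier invariants are due to Sopenko and are defined for invertible states of spin systems. The index of \cite{Sop24} uses permutations of several copies of the state and conjecturally measures $c_-$ modulo $24$. Its refinement \cite{Sop25} uses reflection positivity and conjecturally determines $c_-$. The non-triviality result of \cite{JST} also rests on permutation anomalies \cite{Bis,EG}. The modular commutator \cite{KSKA} and its R\'enyi version \cite{GL} are real-valued formulas for $c_-$ in terms of modular Hamiltonians, but they are conjectural and can take spurious values. The last assertion of Corollary C is the analogue for nets of a well-known consequence of Zhu's theorem for vertex operator algebras \cite{Zhu}.
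\end{remark}

\begin{remark}
Several ideas come from earlier work. In a chiral field theory, the entanglement entropy of an interval shifts under a boost at one endpoint \cite{CDIP,IW}. The number $\kappa$ is an operator-algebraic form of this effect. A physical argument that such theories admit no tensor factorization is given in \cite{HOW}. The comparison of a torus with its covers is the method of permutation orbifolds \cite{Ban,LX,Xu}. Truncated flips appear in \cite{Sop24,JST,Yang}, and the sign in Proposition \ref{prop:sign} is Connes' obstruction \cite{Con}. Lemma \ref{lem:trunc} adapts the argument of \cite{GNVW}.
\end{remark}

\subsection{Notations and conventions}
We use the definitions of \cite{JST}, which we recall briefly.
\begin{itemize}
\item A \emph{quasi-local algebra} $\CA$ over $X$ is a $C^*$-algebra generated by an increasing net of von Neumann algebras $\CA_U$, with $U\subset X$ finite, which commute for disjoint $U$. A \emph{bounded spread isomorphism} is a locally normal isomorphism such that it and its inverse enlarge supports by at most a fixed distance.
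\item $\Mat(X)$ is the tensor product of one type $\mathrm I_\infty$ factor for each site. An algebra $\CA$ is \emph{stable} if $\CA\otimes\Mat(X)\cong\CA$, and \emph{invertible} if $\CA\otimes\tilde\CA\cong\Mat(X)$ for some $\tilde\CA$. The group $\Br(X)$ consists of the stable invertible algebras up to bounded spread isomorphism. The class of an arbitrary invertible $\CA$ is that of $\CA\otimes\Mat(X)$.
\item A \emph{QCA} is a bounded spread automorphism of $\Mat(X)$. The group $\QCA(X)$ consists of QCA modulo finite-depth circuits and the relation $\alpha\sim\alpha\otimes\id$. We have $[\alpha\otimes\beta]=[\alpha]+[\beta]$.
\item An \emph{unentangled} state $\omega_0$ is a product of vector states. A pure state $\omega$ is \emph{invertible} if a circuit takes some $\omega\otimes\tilde\omega$ to an unentangled state. The group $\IP(X)$ consists of invertible states modulo circuits and the relation $\omega\sim\omega\otimes\omega_0$.
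\item For fermions all tensor products are graded. We take unentangled states to be products of even vectors, and on-site identifications to be implemented by even unitaries. Outside Section \ref{sec:swindle} everything is bosonic.
\item Von Neumann algebras have separable predual, and $\otimes$ is the spatial tensor product. The relative commutant of a subalgebra $N$ is written $N^c$. A \emph{flow} is a continuous action of $\RR$. Weights are faithful, normal and semifinite. For a weight $\varphi$ we write $\fn_\varphi=\{x:\varphi(x^*x)<\infty\}$ and $\fm_\varphi=\operatorname{span}\fn_\varphi^*\fn_\varphi$, with GNS map $\Lambda_\varphi$ and modular flow $\sigma^\varphi$.
\end{itemize}

\section{Weights on von Neumann algebras}

We use the following standard results.
\begin{enumerate}[label=(F\arabic*)]
\item If $P$ is a factor and $P\otimes1\subset C\subset P\otimes Q$, then $C=P\otimes(C\cap Q)$ \cite{GK}.
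\item If $\beta_1\otimes\beta_2$ is an inner automorphism of a tensor product of two factors, then $\beta_1$ and $\beta_2$ are inner \cite{Kal}.
\item The modular flows of $P$ are exactly the perturbations of any one of them by continuous unitary cocycles. On a factor, the modular flow determines the weight up to a scalar. If $P\subset B(H)$, every modular flow of $P$ is implemented by a one-parameter unitary group on $H$ \cite[Ch.~VIII, IX]{Tak}.
\item Let $a$ be entire for $\sigma=\sigma^\varphi$, let $x\in\fn_\varphi$ and let $y\in\fm_\varphi$. Then $xa\in\fn_\varphi$ and $ay,ya\in\fm_\varphi$, and we have \cite[Ch.~VIII]{Tak}
\[
\Lambda_\varphi(xa)=J\sigma_{i/2}(a)^*J\Lambda_\varphi(x),\qquad
\varphi(ay)=\varphi(y\,\sigma_{-i}(a)).
\]
Moreover, $a^*\in\fn_\varphi$ if and only if $\sigma_{-i/2}(a)\in\fn_\varphi$, with equal $L^2$-norms.
\item The Borel cohomology groups $H^2(\RR,\TT)$ and $H^3(\RR,\TT)$ vanish \cite{Moo,Wig}. Borel homomorphisms of Polish groups are continuous, and continuous surjective homomorphisms of Polish groups have Borel sections \cite{Kec}.
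\end{enumerate}

\begin{lemma}\label{lem:weights}
Let $P,P_1,P_2$ be factors.
\begin{enumerate}
\item A flow on $P$ which at each time agrees with a given modular flow up to an inner automorphism is itself modular.
\item An automorphism of $P$ commuting with $\sigma^\varphi$ multiplies $\varphi$ by a constant. For a flow $\theta$ commuting with $\sigma^\varphi$, we have $\varphi\circ\theta_s=e^{\lambda s}\varphi$ for some $\lambda\in\RR$.
\item If the modular flow of a weight on $P_1\otimes P_2$ preserves $P_1$, then the weight is a tensor product.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose the implementing unitaries in a Borel way. They satisfy the cocycle identity up to a scalar $2$-cocycle. By (F5) we can remove this scalar, and the resulting cocycle is continuous. Now apply (F3).

(2) The transformed weight has the same modular flow, so (F3) applies. For a flow, the constants form a Borel homomorphism $\RR\to\RR_{>0}$.

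(3) The flow has the form $\beta^1\otimes\beta^2$, and it agrees with the modular flow of a product state up to inner automorphisms. By (F2) and (1), both $\beta^1$ and $\beta^2$ are modular. Now apply (F3).
\end{proof}

\section{Quantum cellular automata and invertible states}\label{sec:swindle}

The map $[\alpha]\mapsto[\omega_0\alpha]$ is a homomorphism $\QCA(X)\to\IP(X)$ \cite{JST}. We invert it by an Eilenberg swindle. In \cite{JST} the infinitely many copies in such a swindle are spread along a half-line. Here we put all of them on the same sites, which is possible once a state is given.

Consider pairs $(\CA,\omega)$ consisting of a product algebra and a locally normal state. We write $\cong$ for a bounded spread isomorphism which matches the states. Let $(H_\omega,\Omega_\omega)$ be the GNS space and vector. On the infinite tensor product $\bigotimes_{n\geq1}(H_\omega,\Omega_\omega)$, let $\CA^\infty_U$ be the von Neumann algebra generated by the copies of $\CA_U$. This net, together with the product vector state, is denoted $(\CA,\omega)^\infty$.

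\begin{lemma}\label{lem:power}
An isomorphism $\alpha:(\CA,\omega)\cong(\CB,\nu)$ induces an isomorphism $\alpha^\infty:(\CA,\omega)^\infty\cong(\CB,\nu)^\infty$ with the same spread. There is a zero-spread isomorphism $(\Mat(X),\omega_0)^\infty\cong(\Mat(X),\omega_0)$.
\end{lemma}

\begin{proof}
The map $\alpha$ is implemented by a unitary $H_\omega\to H_\nu$ taking $\Omega_\omega$ to $\Omega_\nu$. The infinite tensor power of this unitary is therefore defined, and it implements $\alpha^\infty$. If $\omega_0$ is the product of vectors $\xi_x\in H_x$, then regrouping the factors by site identifies $\Mat(X)^\infty_U$ with $\bigotimes_{x\in U}B\big(\bigotimes_{n}(H_x,\xi_x)\big)$, and the state is again unentangled.
\end{proof}

\begin{proof}[Proof of Theorem A]
Write $\Mat=\Mat(X)$. Suppose that $\omega_0\alpha$ is in the trivial phase. After stabilizing $\alpha$ and composing with a circuit, we may assume $\omega_0\alpha=\omega_0$. By Lemma \ref{lem:power}, $\alpha^\infty$ is then a QCA. Relabeling the copies is a zero-spread isomorphism which conjugates $\alpha\otimes\alpha^\infty$ to $\alpha^\infty$. Hence $[\alpha]+[\alpha^\infty]=[\alpha^\infty]$, and $[\alpha]=0$.

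Now let $\omega$ be invertible with inverse $\tilde\omega$, and put $\mathcal N=(\Mat\otimes\Mat,\omega\otimes\tilde\omega)^\infty$. By invertibility and Lemma \ref{lem:power}, $\mathcal N\cong(\Mat,\omega_0)$. Relabeling only the copies of $\omega$ gives a zero-spread isomorphism $(\Mat,\omega)\otimes\mathcal N\cong\mathcal N$. Therefore
\[
(\Mat\otimes\Mat,\omega\otimes\omega_0)\cong(\Mat,\omega_0),
\]
so a stabilization of $\omega$ has the form $\omega_0\alpha$.

For fermions, the GNS space of a graded state has a grading for which $\Omega_\omega$ is even. The same argument then applies with graded tensor products.
\end{proof}

\section{Invertible quasi-local algebras over $\ZZ$}

From now on we work with a single factor, obtained by completing a quasi-local algebra over $\ZZ$ in a suitable state.

\subsection{Split states and segments}

\begin{definition}
A locally normal state $\omega$ on a quasi-local algebra $\CA$ over $\ZZ$ is \emph{split} if $\pi_\omega(\CA)''$ is a factor and, for some $n$, the algebras $\pi_\omega(\CA_{\leq-n})''$ and $\pi_\omega(\CA_{\geq n})''$ generate their spatial tensor product.
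\end{definition}

Let $\CA$ and $\tilde\CA$ be stable, with a bounded spread identification $\CA\otimes\tilde\CA=\Mat(\ZZ)$.

\begin{lemma}
Both $\CA$ and $\tilde\CA$ have split states.
\end{lemma}

\begin{proof}
Let $\omega$ and $\tilde\omega$ be the restrictions of an unentangled state to $\CA$ and $\tilde\CA$. The state $\nu=\omega\otimes\tilde\omega$ on $\Mat(\ZZ)$ factorizes over any two regions farther apart than a fixed distance. Put $D=\pi_\nu(\Mat(\ZZ))''$. Finite intervals give type I subfactors of $D$. Hence a central element of $D$ is a weak limit of observables outside any given finite interval, and factorization forces it to be a scalar.

The relative commutant of a long interval is thus a factor. It is generated by the two half-line algebras, and $\nu$ is a normal product state for them. So it is their spatial tensor product \cite[Section 2]{JST}. Since $D=\pi_\omega(\CA)''\otimes\pi_{\tilde\omega}(\tilde\CA)''$, both $\omega$ and $\tilde\omega$ are split.
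\end{proof}

Choose any split states $\omega,\tilde\omega$, and put $M=\pi_\omega(\CA)''$, $\tilde M=\pi_{\tilde\omega}(\tilde\CA)''$ and $D=M\otimes\tilde M$. For a finite or infinite interval $I$, let $D_I\subset D$ be the weak closure of $\Mat(I)$, and put
\[
M_I=M\cap D_I,\qquad \tilde M_I=\tilde M\cap D_I .
\]
Let $I^+$ be $I$ enlarged by one site on each side. After grouping sites into large enough blocks, we have:
\begin{enumerate}[label=(S\arabic*)]
\item $D_\ZZ=D$, and $D_{I\cup I'}=D_I\otimes D_{I'}$ for adjacent disjoint intervals. For finite $I$, the factor $D_I$ is of type $\mathrm I_\infty$.
\item $D_I\subset M_{I^+}\otimes\tilde M_{I^+}$.
\item For finite $I$ there is a type I factor between $M_I$ and $M_{I^+}$, and likewise for $\tilde M$.
\end{enumerate}
Property (S1) holds because the states are split, and (S2) is bounded spread. Property (S3) follows from the weak split property of stable invertible algebras \cite[Section 3]{JST}: there is an $l$ such that every inclusion $\CA_U\subset\CA_{U^{+l}}$ has an intermediate type I factor.

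\begin{definition}
A \emph{segment} is a factor $M$, together with $\tilde M$ and the $D_I$, satisfying (S1)--(S3). A \emph{stabilization} of a segment is obtained by tensoring $M$ or $\tilde M$ with finitely many type I factors, called \emph{ancillas}, each placed at one site.
\end{definition}

Stabilizations and tensor products of segments are segments, and the definition is symmetric in $M$ and $\tilde M$. We say that an automorphism is \emph{trivial} on a subalgebra if it fixes it pointwise.

\begin{lemma}\label{lem:duality}
Let $M$ be a segment and $a\le b$.
\begin{enumerate}
\item An element of $M$ which commutes with $M_{[a-1,b+1]}$ lies in $M_{\leq a}\vee M_{\geq b}$.
\item An automorphism of $M$ which is trivial on $M_{\le a}$ and on $M_{\geq b}$ is implemented by a unitary in $M_{[a,b]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S2) the element commutes with $D_{[a,b]}$. So it lies in $D_{<a}\otimes D_{>b}$, which is contained in $(M_{\le a}\vee M_{\geq b})\otimes\tilde M$. Apply a normal state to the second factor.

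(2) The automorphism tensored with $\id_{\tilde M}$ is trivial on $D_{<a}$ and $D_{>b}$. It is therefore implemented by a unitary in the type I factor $D_{[a,b]}$. This unitary commutes with $\tilde M$, so it lies in $M$.
\end{proof}

\subsection{Truncations and partial flips}

\begin{lemma}\label{lem:trunc}
Let $a'<a<b<b'$ with $b-a\geq10$. There is a stabilization $\hat M$ of $M$, with ancillas at $a$ and $b$, which has the following property. For every $\beta\in\Aut(M)$ preserving $M_{\le a'}$ and $M_{\geq b'}$, we can write
\[
\Ad v\circ(\beta\otimes\id)=g^-g^+ .
\]
Here $g^-\in\Aut(\hat M)$ is trivial on $\hat M_{>a}$, $g^+\in\Aut(\hat M)$ is trivial on $\hat M_{<b}$, and $v\in\hat M$ is a unitary commuting with $M_{>b'+1}$.
\end{lemma}

\begin{proof}
Let $\gamma=\beta\otimes\id_{\tilde M}$. It preserves $M_{\geq b'}\otimes\tilde M_{\geq b'}$, which lies between $D_{>b'}$ and $D_{\geq b}$. Hence $\gamma(D_{\geq b})\supset D_{>b'}$, and similarly $\gamma(D_{\le a})\supset D_{<a'}$. By (F1), the factors $\gamma(D_{\le a})$, $\gamma(D_{(a,b)})$ and $\gamma(D_{\geq b})$ induce a decomposition of $D_{[a'-1,b'+1]}$ into three tensor factors. All three are infinite-dimensional, hence of type $\mathrm I_\infty$. So there is a unitary $v\in D_{[a'-1,b'+1]}$ with $\Ad v\circ\gamma=g^-g^+$, where $g^-$ acts only on $D_{\le a}$ and $g^+$ acts only on $D_{\geq b}$.

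The automorphism $g^+$ is trivial on $\tilde M_{<b}$ and on $\tilde M_{>b'+1}$. Choose a type I factor $N_+$ between $\tilde M_{[b-2,b'+3]}$ and $\tilde M_{[b-3,b'+4]}$. By Lemma \ref{lem:duality}(1), $g^+$ is trivial on the relative commutant of $N_+$ in $\tilde M$. Choose $N_-$ in the same way on the left. These two factors commute, and they do not depend on $\beta$.

Now $\gamma$, $g^-$ and $g^+$ are all trivial on the relative commutant of $N_-\otimes N_+$ in $\tilde M$. Hence they restrict to $\hat M=M\otimes N_-\otimes N_+$, and $v\in\hat M$. Regard $N_-$ and $N_+$ as ancillas at the sites $a$ and $b$.
\end{proof}

\begin{definition}
A \emph{partial flip at $p$} is an automorphism $F$ of $M\otimes M$ which is trivial on $M_{<p}\otimes M_{<p}$ and equals the flip $x\otimes y\mapsto y\otimes x$ on $M_{>p+2}\otimes M_{>p+2}$.
\end{definition}

Partial flips exist after stabilizing $M$. To see this, apply Lemma \ref{lem:trunc} to the flip of the segment $M\otimes M$, with $b=p$, $b'=p+1$ and ancillas of the form $N_\pm\otimes N_\pm$, and take $F=g^+$. A partial flip extends to any further ancillas, by the flip on those at sites $\geq p$ and by the identity on the rest.

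By Lemma \ref{lem:duality}(2), $F^2=\Ad u$ for a unitary $u\in(M\otimes M)_{[p-1,p+3]}$. Since $F$ commutes with $F^2$, we have $F(u)=\epsilon u$ for a phase $\epsilon$.

\begin{prop}\label{prop:sign}
For every partial flip, $F(u)=u$.
\end{prop}

\begin{proof}
Let $J$ be the modular conjugation of $L^2(M\otimes M)$, and let $U$ be the canonical implementation of $F$. Then $UJ=JU$ and $U^2=uJuJ$. The antiunitary $\Theta=u^*JU$ satisfies
\begin{equation}\label{eq:theta}
\Theta x\Theta^{-1}=JF(x)J,\qquad \Theta\,JF(x)J\,\Theta^{-1}=x\qquad(x\in M\otimes M),
\end{equation}
and these relations determine it up to a phase. We compute $\Theta^2=JF(u)^*uJ=\epsilon$. Put
\[
P=(M\otimes1)\vee JF(1\otimes M)J .
\]
If $F$ is replaced by $\Ad w\circ F$, then $P$ and $\Theta$ are conjugated by $JwJ$, up to the phase of $\Theta$.

Define $\tilde P$ and $\tilde\Theta$ in the same way from a partial flip $\tilde F$ at $p$ for a stabilization of $\tilde M$. Write $D=D_-\otimes D_+$ with $D_+=D_{\geq p}$, and let $S$ be the automorphism of $D\otimes D$ which flips the two copies of $D_+$. Then $F\otimes\tilde F$ agrees with $S$ outside a finite interval, so the two differ by an inner automorphism. Let $H_\pm=L^2(D_\pm)$, with conjugations $J_\pm$. On $H_-\otimes H_-\otimes H_+\otimes H_+$, the algebra and the antiunitary associated with $S$ are
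\[
D_-\otimes D_-'\otimes B(H_+)\otimes1,\qquad J_-\otimes J_-\otimes\big((J_+\otimes J_+)\circ\mathrm{swap}\big).
\]
This is a factor in standard form together with a modular conjugation. Hence $P\otimes\tilde P$ is a factor and $\Theta\otimes\tilde\Theta$ is a modular conjugation for it.

In particular, $P$ is an infinite factor and $\Theta P\Theta^{-1}=P'$. So $P$ acts in standard form, and the same holds for $\tilde P$. Let $J_P$ and $J_{\tilde P}$ be modular conjugations for them. By uniqueness of the standard form, two modular conjugations on the same Hilbert space are conjugate by a unitary of the commutant. Therefore $\Theta J_P\otimes\tilde\Theta J_{\tilde P}$ implements an inner automorphism of $P\otimes\tilde P$. By (F2), $\Theta J_P$ implements an inner automorphism of $P$. Thus $\Theta=xJ_Py$ for unitaries $x,y\in P$, and
\[
\epsilon=\Theta^2=xy\cdot J_P\,yx\,J_P .
\]
Since this is a scalar, $xy=yx$ is a scalar $\mu$. Hence $\epsilon=\mu\bar\mu=1$.
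\end{proof}

\section{The chiral central charge}

\subsection{Local weights}

\begin{definition}
Let $b-a\geq10$. A weight $\varphi$ on a segment $M$ is \emph{local, with window $(a,b)$}, if $\sigma^\varphi_t=\alpha^-_t\alpha^+_t$, where $\alpha^-$ is a flow trivial on $M_{>a}$ and $\alpha^+$ is a flow trivial on $M_{<b}$.
\end{definition}

By (S2), $\alpha^-\otimes\id$ acts only on $D_{\le a+1}$ and $\alpha^+\otimes\id$ acts only on $D_{\geq b-1}$. So the two flows commute and are determined by $\varphi$. By Lemma \ref{lem:weights}(2) there is a real number $\kappa(\varphi)$ with
\begin{equation}\label{eq:kappa}
\varphi\circ\alpha^\pm_s=e^{\pm\kappa(\varphi)s}\varphi .
\end{equation}
Tensoring $\varphi$ with the trace on an ancilla gives a local weight with the same window and the same $\kappa$.

\begin{prop}\label{prop:exist}
For every window $(a,b)$, some stabilization of $M$ has a local weight with this window.
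\end{prop}

\begin{proof}
Choose $a'<a$ and $b'>b$. We first find a modular flow to which Lemma \ref{lem:trunc} applies. Let
\[
Q=M_{\le a'}\vee M_{\geq b'}\cong M_{\le a'}\otimes M_{\geq b'},
\]
and let $N\subset M$ be a type I factor containing $M_{[a'-1,b'+1]}$. By Lemma \ref{lem:duality}(1), $N^c\subset Q$. So $Q=K\otimes N^c$ with $K\subset N$, by (F1). A modular flow of $K$ is implemented by a unitary group in $N$. Hence $M=N\otimes N^c$ has a modular flow which restricts to a modular flow of $Q$. After perturbing by a cocycle in $Q$, the restriction is the modular flow of a product state on $M_{\le a'}\otimes M_{\geq b'}$. We obtain a modular flow $\sigma$ of $M$ which preserves both $M_{\le a'}$ and $M_{\geq b'}$.

Let $\hat M$ be given by Lemma \ref{lem:trunc}, and extend $\sigma$ trivially to the ancillas. Consider the quadruples $(v,t,g^-,g^+)$ with $\Ad v\circ\sigma_t=g^-g^+$, where $g^-$ is trivial on $\hat M_{>a}$ and $g^+$ is trivial on $\hat M_{<b}$. They form a closed subgroup of the Polish group $(U(\hat M)\rtimes\RR)\times\Aut(\hat M)^2$, and this subgroup maps onto $\RR$. By (F5) we can choose $g^\pm_t$ in a Borel way.

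The map $t\mapsto g^-_tg^+_t$ is a homomorphism modulo inner automorphisms. The two families act on different tensor factors of $\hat M\otimes\tilde M$, so (F2) gives
\[
g^+_sg^+_t=\Ad w_{s,t}\circ g^+_{s+t}.
\]
The unitaries $w_{s,t}\in\hat M$ can be chosen Borel, and they commute with $\hat M_{<b}$. Since $H^3(\RR,\TT)=0$, we can adjust their phases so that
\begin{equation}\label{eq:cocycle}
w_{s,t}\,w_{s+t,r}=g^+_s(w_{t,r})\,w_{s,t+r}.
\end{equation}
We now use the standard untwisting of a twisted action \cite{Sut,PR}. Add an ancilla $B(L^2(\RR))$ at the site $b$, and define unitaries $V_s\in\hat M\otimes B(L^2(\RR))$ by
\[
(V_s\xi)(r)=w_{s,r-s}^*\,\xi(r-s).
\]
Equation \eqref{eq:cocycle} gives $V_s\,(g_s^+\otimes\id)(V_t)\,w_{s,t}=V_{s+t}$. So $\alpha^+_s=\Ad V_s\circ(g^+_s\otimes\id)$ is a Borel homomorphism, hence a flow. It is trivial on the sites $<b$. Construct $\alpha^-$ in the same way, with an ancilla at $a$. The flow $\alpha^-\alpha^+$ agrees with $\sigma$ up to inner automorphisms, so it is modular by Lemma \ref{lem:weights}(1).
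\end{proof}

\begin{theorem}\label{thm:invariant}
Let $\CA$ be a stable invertible quasi-local algebra over $\ZZ$. The number
\[
c_-(\CA)=\frac{12}{\pi}\,\kappa(\varphi)
\]
does not depend on the inverse, the split state, the stabilization or the local weight $\varphi$. It defines a homomorphism $c_-:\Br(\ZZ)\to\RR$.
\end{theorem}

\begin{proof}
Let $\varphi$ be local on $M$. Let $\tilde\varphi$ be local on $\tilde M$, with flows $\tilde\alpha^\pm$ and with a window containing that of $\varphi$. For $m$ in the middle of the smaller window, the modular flow of $\varphi\otimes\tilde\varphi$ preserves $D_{\le m}$. By Lemma \ref{lem:weights}(3), $\varphi\otimes\tilde\varphi=\psi_-\otimes\psi_+$ on $D_{\le m}\otimes D_{>m}$. The flow $\alpha^+\otimes\tilde\alpha^+$ equals $\id\otimes\sigma^{\psi_+}$, so it preserves this weight. Hence
\[
\kappa(\varphi)=-\kappa(\tilde\varphi).
\]
Given two choices of split state, stabilization and local weight for $\CA$, Proposition \ref{prop:exist} provides a single $\tilde\varphi$ whose window contains both windows. So the two values of $\kappa$ agree.

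Changing the inverse or the block size moves the algebras $M_I$ by a bounded distance. A weight with a long enough window is local for both choices, so $\kappa$ does not change. A bounded spread isomorphism transports all the data, so $c_-$ depends only on the Brauer class. Finally, a tensor product of local weights with a common window is local, and the values of $\kappa$ add.
\end{proof}

\subsection{Holomorphic conformal nets}

We recall some standard properties of a diffeomorphism covariant net $\CA$ on $S^1=\RR\cup\{\infty\}$, with vacuum $\Omega$ and central charge $c$ \cite{GF,GW,CW,MTW}. We orient $\RR$ so that the translations generated by the positive energy move observables to the right. The opposite orientation changes the sign of $c_-$.

Each smooth real vector field $v$ has a self-adjoint generator $T(v)$, and $e^{itT(v)}$ implements the flow of $v$. The smooth vectors of $L_0$ form a common core, which is invariant under these unitaries and on which $T$ is linear in $v$. We have $\langle\Omega,T(v)\Omega\rangle=0$ and
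\begin{equation}\label{eq:vir}
\langle\Omega,[T(v),T(w)]\Omega\rangle=\frac{ic}{24\pi}\int v'''(x)\,w(x)\,dx .
\end{equation}
The net satisfies Haag duality and the split property. For $I=(0,\infty)$, the vacuum state $\omega$ on the factor $M=\CA(I)$ has modular group $e^{-2\pi itT(f)}$, where $f=x\partial_x$.

\begin{theorem}\label{thm:cft}
If $\CA$ is holomorphic, then $c_-(\CA^{\mathrm{dis.}})=c$.
\end{theorem}

\begin{proof}
The algebra $\CA^{\mathrm{dis.}}$ is invertible by \cite[Theorem E]{JST}. On each bounded interval, the map $y\mapsto x=e^y$ agrees with a diffeomorphism of the circle. By covariance it therefore identifies the net on the $y$-line with the net of relatively compact subintervals of $I$. Under this identification $\omega$ is a split state with von Neumann algebra $M$. Tensoring with $\Mat(\ZZ)$ in an unentangled state only adds a type I factor, on which we use the trace. So it suffices to compute $\kappa$ on $M$.

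Let $\eta(y)$ be a smooth function equal to $0$ for $y\le b$ and to $1$ for $y\geq b+1$, with $b$ large. Choose smooth vector fields $f_\pm$ on the circle which equal $\eta(\pm y)f$ on $I$. Let $f_0$ equal $f-f_--f_+$ on $I$ and $0$ elsewhere. It has compact support in $I$. Put
\[
\alpha^\pm_t=\Ad e^{-2\pi itT(f_\pm)}\big|_M,\qquad u_t=e^{-2\pi itT(f-f_0)}e^{2\pi itT(f)} .
\]
The unitary $u_t$ implements a diffeomorphism which is trivial outside $I$, so $u_t\in M$. It is a cocycle for $\sigma^\omega$. Let $\varphi$ be the weight with Connes cocycle $(D\varphi:D\omega)_t=u_t$. Then $\sigma^\varphi=\alpha^-\alpha^+$, so $\varphi$ is local. Write $\kappa=\kappa(\varphi)$.

Consider the states $\omega_s=\omega\circ\alpha^+_{-s}$. By \eqref{eq:kappa} and the chain rule for Connes cocycles,
\[
(D\omega_s:D\omega)_t=e^{-i\kappa st}\,\alpha^+_s(u_t)^*\,u_t .
\]
Applied to $\Omega$, the left side is $\Delta_s^{it}\Omega$, where $\Delta_s$ is the relative modular operator. The right side applied to $\Omega$ is differentiable at $t=0$, because $u_t$ has derivative $2\pi iT(f_0)$ on smooth vectors. So $\Omega$ lies in the domain of $\log\Delta_s$. With $U_s=e^{-2\pi isT(f_+)}$ we obtain
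\[
h(s):=\langle\Omega,\log\Delta_s\,\Omega\rangle=-\kappa s-2\pi\langle\Omega,U_sT(f_0)U_s^*\Omega\rangle .
\]
The function $h$ is smooth by the transformation law of $T$, and $h(0)=0$. Jensen's inequality gives $h(s)\le\log\|\Delta_s^{1/2}\Omega\|^2=\log\omega_s(1)=0$. Hence $h'(0)=0$. By \eqref{eq:vir},
\[
\kappa=4\pi^2i\,\langle\Omega,[T(f_+),T(f_0)]\Omega\rangle
=-\frac{\pi c}{6}\int(\eta'''-\eta')(1-\eta)\,dy=\frac{\pi c}{12}. \qedhere
\]
\end{proof}

\section{Quantization of the chiral central charge}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:quant}
Every local weight on a segment satisfies $e^{3i\kappa}=1$. Hence $c_-(\Br(\ZZ))\subset8\ZZ$.
\end{theorem}

We first construct operators which are localized in a chain of overlapping regions and whose products have finite weight. We then compare two orderings of such a product, once in a single copy of the system and once in two copies.

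\subsection{A chain of integrable operators}

Fix sites $p<m_1<\dots<m_5<q$ with consecutive distances at least $20$. By the proof of Theorem \ref{thm:invariant}, we may choose the local weight freely. After stabilizing, we may therefore assume that $M$ and $\tilde M$ have local weights $\varphi$ and $\tilde\varphi$ whose windows contain $[p-20,q+20]$, and that $M$ has partial flips at $p$ and at $q$.

Take five copies $\tilde M^1,\dots,\tilde M^5$ of $\tilde M$, acting in standard form on $H_1,\dots,H_5$. We treat $B(H_j)$ as an ancilla at the site $m_j$, and put
\[
\hat M=M\otimes\bigotimes_jB(H_j),\quad \hat\varphi=\varphi\otimes\Tr,\qquad
P=M\otimes\bigotimes_j\tilde M^j\subset\hat M,\quad \Psi=\varphi\otimes\tilde\varphi^{\otimes5}.
\]
The weight $\hat\varphi$ is local, with the same flows $\alpha^\pm$ and the same $\kappa$ as $\varphi$.

Let $D^j=M\otimes\tilde M^j$. The algebras $P_j=D^j_{\le m_j}\otimes\tilde M^1\otimes\dots\otimes\tilde M^{j-1}$ are tensor factors of $P$, and by (S2) they increase with $j$. By (F1) there is a decomposition into factors
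\[
P=A_0\otimes A_1\otimes\dots\otimes A_5,\qquad P_j=A_0\otimes\dots\otimes A_{j-1}.
\]
Here $A_0=D^1_{\le m_1}$ and $A_5=D^5_{>m_5}$. For $1\le j\le4$, the identity $A_j=P_j^c\cap P_{j+1}$ and (S2) give
\begin{equation}\label{eq:Aj}
A_j\subset M_{[m_j,m_{j+1}+1]}\otimes\tilde M^j\otimes\tilde M^{j+1}.
\end{equation}
Thus $A_j$ commutes with $B(H_m)$ unless $m\in\{j,j+1\}$. The flow $\alpha^-$ is trivial on every $A_j$ except $A_0$, and $\alpha^+$ is trivial on every $A_j$ except $A_5$.

The flows $\alpha^\pm$ and the five copies of $\tilde\alpha^\pm$ define an action $\theta$ of $\RR^{12}$ on $P$. It preserves each $P_j$, hence each $A_j$, and its diagonal is $\sigma^\Psi$. By Lemma \ref{lem:weights}, $\Psi=\psi_0\otimes\dots\otimes\psi_5$, and $\theta$ rescales each $\psi_j$ exponentially.

\begin{definition}
An element $x\in A_j$ is \emph{smooth} if it is entire for $\theta$, and $\theta_z(x)$ and $\theta_z(x^*)$ lie in $\fn_{\psi_j}$ with $L^2$-norms locally bounded in $z\in\mathbb C^{12}$.
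\end{definition}

Gaussian averages over $\theta$ of elements of $\fm_{\psi_j}$ are smooth. So the smooth elements form a $*$-algebra which is dense in $L^2(A_j)$. Averaging a sequence of positive contractions in $\fm_{\psi_j}$ that tends to $1$ gives positive smooth elements $o_\lambda$ with $\theta_z(o_\lambda)\to1$ boundedly and $*$-strongly for each $z$. We call such a sequence an \emph{approximate unit}.

Choose unit vectors $\xi_j\in H_j$ whose vector states on $\tilde M^j$ are bounded by a multiple $C\tilde\varphi$ of $\tilde\varphi$. Such vectors are dense in the unit sphere. Let $k_j\in B(H_j)$ be the projection onto $\xi_j$.

\begin{lemma}\label{lem:HS}
Let $w$ be a product, in any order, of smooth elements and projections $k_j$, in which every $k_j$ occurs. Then $\Lambda_\Psi(y)\mapsto\Lambda_{\hat\varphi}(yw)$, for $y\in\fn_\Psi$, is a well-defined bounded operator. Its norm is locally bounded under complex translations of the smooth factors. If some smooth factors run through approximate units, the operator converges strongly to the one for the word with those factors deleted.
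\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,5\}$, let $\Psi_S$ be the weight obtained from $\Psi$ by replacing $(\tilde M^j,\tilde\varphi)$ with $(B(H_j),\Tr)$ for $j\in S$. Thus $\Psi_\emptyset=\Psi$ and $\Psi_{\{1,\dots,5\}}=\hat\varphi$. On $P$, the modular flow of $\Psi_S$ is a one-parameter subgroup of $\theta$. It also fixes $k_j$ for $j\in S$. By (F4), right multiplication by a smooth element, or by $k_j$ with $j\in S$, is bounded on $L^2(\Psi_S)$. If $j\notin S$ and $x\in\fn_{\Psi_S}$, the choice of $\xi_j$ gives
\[
\Psi_{S\cup\{j\}}(k_jx^*xk_j)\le C\,\Psi_S(x^*x).
\]
Start with $y$ and multiply on the right by the factors of $w$ one at a time, adding $j$ to $S$ at the first occurrence of $k_j$. This expresses the map as a product of bounded operators. The last two claims follow from the formula for right multiplication in (F4).
\end{proof}

\begin{definition}
A \emph{$j$-letter}, for $1\le j\le5$, is an element $s\,k_j\,t$, where each of $s$ and $t$ is the product of a smooth element of $A_{j-1}$ and a smooth element of $A_j$. An \emph{inner $j$-letter} is defined in the same way with the factors from $A_0$ and $A_5$ omitted. A \emph{layer} is a product, in any order, of one $j$-letter for each $j$.
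\end{definition}

A $j$-letter and an $m$-letter commute if $|j-m|\geq2$.

\begin{corollary}\label{cor:layer}
Every layer lies in $\fn_{\hat\varphi}\cap\fn_{\hat\varphi}^*$. This remains true if one of its letters $sk_jt$ is replaced by $sk_j$ or by $k_jt$.
\end{corollary}

\begin{proof}
Suppose that no factor $s$ has been removed. Then the first factor from each $A_j$ precedes both $k_j$ and $k_{j+1}$, so it can be moved to the front. The product takes the form $yw$ of Lemma \ref{lem:HS}, and so lies in $\fn_{\hat\varphi}$. The same holds for its complex translates under $\sigma^{\hat\varphi}$, so its adjoint lies in $\fn_{\hat\varphi}$ by (F4). If a factor $s$ has been removed, apply this argument to the adjoint.
\end{proof}

Fix inner letters $x_1,\dots,x_5$, and put
\[
n_j=x_jx_{j-1}\cdots x_1\cdot x_{j+1}\cdots x_5 .
\]
Thus $n_1=x_1\cdots x_5$ and $n_5=x_5\cdots x_1$. Let $A_\out=A_0\otimes A_5$ and $\psi_\out=\psi_0\otimes\psi_5$. The argument of Corollary \ref{cor:layer} also gives
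\begin{equation}\label{eq:bound}
\|\Lambda_{\hat\varphi}(yn)\|\le C'\,\|\Lambda_{\psi_\out}(y)\|\qquad\text{for }y\in\fn_{\psi_\out}\text{ and }n\in\{n_j,n_j^*\}.
\end{equation}
We call $y\in A_\out$ \emph{elementary} if $y=lr$ with $l\in A_0$ and $r\in A_5$ smooth. The elementary elements span a dense subspace of $L^2(A_\out)$, and so do their pairwise products.

\subsection{The twist identity}

\begin{lemma}\label{lem:twist}
Let $d\geq2$ and $1\le j\le5-d$. For elementary $y_1,y_1',\dots,y_d,y_d'$,
\begin{equation}\label{eq:twist}
\hat\varphi\Big(\prod_{\nu=1}^d y_\nu\,n_j\,y_\nu'\Big)=e^{i\kappa}\,\hat\varphi\Big(\prod_{\nu=1}^d y_\nu\,n_{j+d}\,y_\nu'\Big).
\end{equation}
\end{lemma}

\begin{proof}
In each factor of the product, absorb the $A_0$-parts of $y_\nu,y_\nu'$ into $x_1$ and their $A_5$-parts into $x_5$. The word on the left becomes a product of $d$ layers, all with the same order of indices.

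Write such a word as $xw$, where $x$ is an $m$-letter with $m\le4$. The first $m$-letter in $w$ can be split as $(sk_m)(k_mt)$. Cutting $w$ at this point and applying Corollary \ref{cor:layer} to the two sides shows that $w\in\fm_{\hat\varphi}$. By (F4),
\[
\hat\varphi(xw)=\hat\varphi\big(w\,\alpha^-_{-i}(x)\big).
\]
Here $\alpha^-_{-i}(x)$ is again an $m$-letter, and it equals $x$ unless $m=1$. The new word is again a product of $d$ layers with a common order of indices, so the step can be repeated.

Moving the first $j$ letters to the end in this way changes the order in every layer from that of $n_j$ to that of
\[
x_{j+1}\cdots x_5\cdot x_j\cdots x_1=n_{j+1}.
\]
Next move the first $j+1$ letters, and continue for $d$ rounds in all. Each round moves exactly one $1$-letter and no $5$-letter. At the end every $1$-letter has been moved once, and the $1$-letters are back in their original order. The resulting word is $\alpha^-_{-i}(w')$, where $w'$ is the word on the right of \eqref{eq:twist}.

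The function $z\mapsto\hat\varphi(\alpha^-_z(w'))$ is entire, by the local bounds in Lemma \ref{lem:HS}. For real $z$ it equals $e^{-\kappa z}\hat\varphi(w')$ by \eqref{eq:kappa}. Now take $z=-i$.
\end{proof}

\begin{corollary}\label{cor:cover}
For all $y,y'\in\fm_{\psi_\out}$,
\begin{equation}\label{eq:cover}
\hat\varphi(n_1yn_1\cdot n_1y'n_1)=e^{i\kappa}\,\hat\varphi(n_5yn_5\cdot n_5y'n_5).
\end{equation}
\end{corollary}

\begin{proof}
Take $d=4$ and $j=1$ in Lemma \ref{lem:twist}, with $y=y_1'y_2$ and $y'=y_3'y_4$. Each side is an inner product
\[
\big\langle\Lambda_{\hat\varphi}(n^*y^*n^*y_1^*),\ y_2'y_3\,\Lambda_{\hat\varphi}(ny'ny_4')\big\rangle ,\qquad n=n_1\text{ or }n_5 .
\]
Let $y_1,y_2',y_3,y_4'$ run through approximate units. By (F4) we obtain \eqref{eq:cover} for these $y$ and $y'$. By \eqref{eq:bound}, both sides are bounded forms in $\Lambda_{\psi_\out}(y^*)$ and $\Lambda_{\psi_\out}(y')$, so the identity extends by density.
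\end{proof}

\subsection{Two copies glued along an interval}

Choose a type I factor $N_0$ between $M_{[m_1-1,m_5+2]}$ and $M_{[m_1-2,m_5+3]}$, and put $N=N_0\otimes\bigotimes_jB(H_j)\subset\hat M$. By \eqref{eq:Aj}, $N$ contains all inner letters.

Let $F$ and $F'$ be the partial flips at $p$ and $q$, with $F^2=\Ad u$. By Lemma \ref{lem:duality}(2), $FF'^{-1}=\Ad W_0$ for a unitary $W_0\in(M\otimes M)_{[p-1,q+3]}$. On the sites $<q$ we have $\Ad W_0=F$. Let $W\in\hat M\otimes\hat M$ be the product of $W_0$ with the swaps of the five spaces $H_j\otimes H_j$. Put $\Phi=\hat\varphi\otimes\hat\varphi$. We need three properties of $W$.
\begin{enumerate}[label=(W\arabic*)]
\item $W$ and $u$ are fixed by the flows $\alpha^\pm\otimes\alpha^\pm$, since they are supported inside the window. They commute with each other by Proposition \ref{prop:sign}.
\item $\Ad W$ is the flip on $N\otimes N$, and $u$ commutes with $N\otimes N$.
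\item $\Ad W$ restricts to an automorphism $\tau$ of $A_0\otimes A_0$ with $\tau^2=\Ad u$. This automorphism rescales $\psi_0\otimes\psi_0$ by a constant and preserves smoothness for the diagonal action of $\theta$.
\end{enumerate}
To check (W3), note that on $A_0\otimes A_0$ the map $\Ad W$ agrees with the product of $F$ and the flip of $\tilde M^1\otimes\tilde M^1$. This product preserves $D^1\otimes D^1$ and acts as the flip on $D^1_{>m_1}\otimes D^1_{>m_1}$. So it preserves the relative commutant $A_0\otimes A_0$, and its square is $\Ad u$. Moreover, $\Ad W$ commutes with the diagonal action of $\theta$, so Lemma \ref{lem:weights}(2) applies. We extend $\tau$ to $A_\out\otimes A_\out$ by the identity on $A_5\otimes A_5$.

\begin{lemma}\label{lem:base}
Put $\mathbf n_j=n_j\otimes n_j$. For all $y\in\fm_{\psi_\out\otimes\psi_\out}$,
\begin{equation}\label{eq:base}
\Phi(W\,\mathbf n_1\,y\,\mathbf n_1)=e^{4i\kappa}\,\Phi(W\,\mathbf n_5\,y\,\mathbf n_5).
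\end{equation}
\end{lemma}

\begin{proof}
The constructions of this section apply to the segment $M\otimes M$. Its algebras are $A_j\otimes A_j$, its projections are $k_j\otimes k_j$, and its scaling rate is $2\kappa$. We use the inner letters $x_j\otimes x_j$, which commute with $W$ by (W2).

Repeat the proof of Lemma \ref{lem:twist} with $d=2$ and with $W$ placed at the front of the word. By (W1), multiplication by $W$ preserves $\fm_\Phi$. Each letter that is moved to the end must first be commuted through $W$. This has no effect on the inner letters, and it applies $\tau$ once to each factor from $A_0\otimes A_0$. For $j=1,3$ and elementary $y_1,y_1',y_2,y_2'$ we get
\[
\Phi\big(W\,y_1\mathbf n_jy_1'\,y_2\mathbf n_jy_2'\big)
=e^{2i\kappa}\,\Phi\big(W\,\tau(y_1)\,\mathbf n_{j+2}\,\tau(y_1'y_2)\,\mathbf n_{j+2}\,\tau(y_2')\big).
\]
Let $y_1$ and $y_2'$ run through approximate units. By \eqref{eq:bound} and (W3), the two limits are bounded forms in the GNS vectors of $y_1'^*$ and $y_2$. By density,
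\[
\Phi(W\mathbf n_j\,y\,\mathbf n_j)=e^{2i\kappa}\,\Phi(W\mathbf n_{j+2}\,\tau(y)\,\mathbf n_{j+2})
\qquad\text{for all }y\in\fm_{\psi_\out\otimes\psi_\out}.
\]
Apply this for $j=1$ and then for $j=3$. The result is \eqref{eq:base} with $\tau^2(y)=uyu^*$ in place of $y$ on the right. The unitary $u$ commutes with $W$ and $\mathbf n_5$ and lies in the centralizer of $\Phi$, so it drops out.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
We evaluate \eqref{eq:cover} and \eqref{eq:base} as traces in $N$. The flow $\sigma^{\hat\varphi}$ is trivial on $N$, so $\hat\varphi=\Tr_N\otimes\psi$ for a weight $\psi$ on $N^c$. By Lemma \ref{lem:duality}(1),
\[
N^c\subset M_{\le m_1}\vee M_{>m_5}\subset A_\out .
\]
Hence $A_\out=K\otimes N^c$ with $K\subset N$. The modular flow of $\psi_\out$ restricts to $\sigma^\psi$ on $N^c$. By Lemma \ref{lem:weights}(3), $\psi_\out=\chi\otimes\psi$ for a weight $\chi$ on $K$.

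By \eqref{eq:bound}, the operators $hn_j$ and $hn_j^*$ are Hilbert--Schmidt in $N$ for $h\in\fn_\chi$. Fix $h\in\fm_\chi$ with $0\le h\le1$. Then $\rho_j=n_jhn_j$ is of trace class. Taking $y=y'=h\otimes z$ in \eqref{eq:cover}, with $z\in\fm_\psi$ positive and non-zero, gives
\begin{equation}\label{eq:one}
\Tr\rho_1^2=e^{i\kappa}\Tr\rho_5^2 .
\end{equation}
By (W2), $W$ is the tensor product of the swap unitary in $N\otimes N$ with a unitary $W'\in N^c\otimes N^c$, and $W'$ lies in the centralizer of $\psi\otimes\psi$. For $y=(h\otimes z)\otimes(h\otimes z')$ with $z,z'\in\fm_\psi$, we therefore have
\[
\Phi(W\mathbf n_j\,y\,\mathbf n_j)=\Tr(\rho_j^2)\cdot(\psi\otimes\psi)\big(W'(z\otimes z')\big).
\]
The last factor is non-zero for suitable $z,z'$, because $W'$ is unitary and the vectors $\Lambda_\psi(z_1)\otimes\Lambda_\psi(z_2)$ are total. So \eqref{eq:base} gives
\begin{equation}\label{eq:four}
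\Tr\rho_1^2=e^{4i\kappa}\Tr\rho_5^2 .
\end{equation}

It remains to choose $h$ and the inner letters so that $\Tr\rho_1^2\neq0$. For $1\le j\le4$, let $a_j\in A_j$ be positive and smooth, and let $o_j\in A_j$ run through an approximate unit. Put
\[
x_j=(o_{j-1}a_j)\,k_j\,(o_{j-1}o_j),
\]
omitting the factors $o_0$, $o_5$ and $a_5$. Let $a=a_1a_2a_3a_4$ and $k=k_1\cdots k_5$. Then $n_1\to ak$ boundedly and $*$-strongly. By Lemma \ref{lem:HS}, $hn_1\to hak$ in the Hilbert--Schmidt norm. Hence
\[
\Tr\rho_1^2=\Tr\big((hn_1^2)^2\big)\longrightarrow\Tr\big((XY)^2\big),\qquad X=k\,ha\,k,\quad Y=k\,a\,k .
\]
Since $h\in A_\out$ commutes with $a$, we have $0\le X\le Y$. Therefore $X^{1/2}YX^{1/2}\geq X^2$, and the limit is
\[
\Tr\big((X^{1/2}YX^{1/2})^2\big)\geq\Tr X^4 .
\]
If $h$ and the $a_j$ are close enough to $1$ in the strong topology, then $X\neq0$ and the limit is positive. So $\Tr\rho_1^2\ne0$ for some choice of letters.

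Comparing \eqref{eq:one} with \eqref{eq:four} gives $e^{3i\kappa}=1$. Hence $c_-=12\kappa/\pi$ lies in $8\ZZ$.
\end{proof}

\end{document}
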